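\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[breaklinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ce}{\mathcal{E}}

\begin{document}
\title[Stationary distributions for ballistic deposition]{A continuum of stationary distributions for ballistic deposition in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ballistic deposition on $\zz^d$, with heights measured relative to the height at the origin, is a Markov process. Chatterjee showed that it has a stationary distribution and conjectured that it has more than one. We prove this conjecture for every $d\ge1$. In fact there are continuum many mutually singular stationary distributions, each with a translation invariant, integrable gradient and a deterministic slope. A stationary distribution is constructed at every extreme slope of the growth speed, and the main work is to show that no extreme slope is isolated.
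\end{abstract}

\maketitle

\section{Introduction}
\subsection{The model}
Attach independent rate one Poisson clocks to the sites of $\zz^d$. In ballistic deposition, the surface at time $t$ is a function $h(t,\cdot):\zz^d\to\zz$, and a ring of the clock at $x$ at time $t$ produces the update
\[
h(t,x)=\max\Bigl\{h(t-,x)+1,\ \max_{1\le i\le d}h(t-,x\pm e_i)\Bigr\},
\]
where $e_1,\dots,e_d$ are the coordinate vectors. The heights grow without bound, so stationarity refers to the centered surface $w(t,x):=h(t,x)-h(t,0)$. This is a Feller Markov process on the space $\Omega:=\{f\in\zz^{\zz^d}:f(0)=0\}$ with the product topology \cite[Theorem 1.5]{chatterjee}.

Chatterjee \cite[Theorem 1.1]{chatterjee} proved that $w$ has at least one stationary distribution, under which the gradient is integrable and translation invariant. He conjectured that there are others \cite[Conjecture 1.4]{chatterjee}.

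\subsection{Results}
Say that a probability measure $\mu$ on $\Omega$ \emph{has slope} $\theta\in\rr^d$ if, under $\mu$, the gradient field $(f(x+e_i)-f(x))_{x,i}$ is translation invariant and integrable, and its averages over the boxes $[-n,n]^d$ converge to $\theta$ almost surely. Measures with different slopes are mutually singular. Our main result is the following.

\begin{thm}\label{mainthm}
For every $d\ge1$, there are continuum many $\theta\in\rr^d$ such that $w$ has a stationary distribution with slope $\theta$. In particular, Conjecture 1.4 of \cite{chatterjee} holds in every dimension.
\end{thm}

The slopes can be described in terms of the growth speed. Given $\theta\in\rr^d$, start the surface from
\begin{equation}\label{initial}
h(0,x)=\lfloor\theta\cdot x+U\rfloor,
\end{equation}
where $U$ is uniform on $[0,1)$ and independent of the clocks. The limit
\[
\Lambda(\theta):=\lim_{t\to\infty}t^{-1}\ee h(t,0)
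\]
exists and is convex in $\theta$ (Lemma \ref{speedlmm}). Call $\theta$ an \emph{extreme slope} if
\[
\Lambda(\theta+b)+\Lambda(\theta-b)>2\Lambda(\theta)\qquad\text{for all }b\ne0.
\]
Equivalently, $(\theta,\Lambda(\theta))$ is an extreme point of the epigraph of $\Lambda$. Let $\ce$ be the set of extreme slopes. Theorem \ref{mainthm} follows at once from the next two results.

\begin{thm}\label{existthm}
Let $\theta\in\ce$, start from \eqref{initial}, and let $\mu_t$ be the law of $w(s,\cdot)$ with $s$ uniform on $[0,t]$. Then $\{\mu_t\}_{t\ge1}$ is tight, and each of its limit points as $t\to\infty$ is a stationary distribution with slope $\theta$. A surface started from such a distribution satisfies $\ee h(t,0)=\Lambda(\theta)t$ for all $t\ge0$.
\end{thm}

\begin{thm}\label{perfectthm}
For every $d\ge1$, the set $\ce$ is nonempty and has no isolated points. Every neighborhood of a point of $\ce$ contains continuum many points of $\ce$.
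\end{thm}

\subsection{Review of the literature}
The law of large numbers for the surface is due to Sepp\"al\"ainen \cite{seppalainen}. Penrose \cite{penrose} developed the path representation and the duality used below. Sudijono \cite{sudijono} recently obtained concentration and a linear variance bound for the height by adapting a martingale of Aldous \cite{aldous}. The proof of Lemma \ref{taillmm}(a) is their argument with a tilt added.

The closest earlier work is \cite{chatterjee}. There, the conjecture is reduced to an unproved uniform integrability property of the surface started with slope $e_1$ \cite[Theorem 1.6]{chatterjee}. The danger is that the tilt might gather into ever rarer and taller cliffs, and so vanish from local limits. Theorem \ref{existthm} uses the same time averages, and excludes this at extreme slopes. The principle that stationary objects exist at extreme points is familiar from the work of Cardaliaguet and Souganidis \cite{cs} on correctors. Related constructions appear in first and last passage percolation \cite{damronhanson,grs}.

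This principle alone does not give non-uniqueness, since the epigraph of $\Lambda$ could be a cone with a single vertex. An isolated extreme slope corresponds, by Legendre duality, to a flat facet of the limit shape, and flat pieces do occur in some growth models \cite{durrettliggett}. Strict convexity and differentiability of the limit shape were recently proved for planar exponential first passage percolation \cite{openai}, and differentiability for the planar corner growth model \cite{jrs}. Those results concern planar models with independent lattice weights, and are not used here.

\subsection{The idea of the proof}
The height is a maximum over space-time paths. Let $q(n)$ be the expected largest amount by which a path in a box of size $n$ beats the speed $\Lambda(\theta)$. If $\theta$ is an isolated extreme slope, then nearly optimal paths can be steered through an open set of directions. We show that any target in this cone can be hit exactly at a polylogarithmic cost. An exceptional path can therefore be collected cheaply, which forces $q(n)\le(\log n)^C$.

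On the other hand, such a bound cannot hold for any $\theta$. If it did, the score of an optimal path would stay so close to a linear function that it could almost never make a jump that remains visible on many dyadic scales. But such a jump can be planted, at a polynomial cost in probability and without disturbing the rest of the path.

\subsection{Open questions}
We do not settle the following questions.
\begin{enumerate}
\item Is there a stationary distribution with slope $\theta$ for every $\theta\in\rr^d$? By Theorem \ref{existthm}, strict convexity of $\Lambda$ would suffice. Our proof does not show that $\ce$ is unbounded or has interior points.
\item Is a stationary distribution determined by its slope in every dimension?
\end{enumerate}

Below, $|\cdot|$ is the maximum norm and $B(x,\rho):=\{y\in\zz^d:|y-x|\le\rho\}$. The letters $C,c$ denote positive constants that may depend on $d$ and $\theta$ and may change from line to line.

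\section{Proof of Theorem \ref{existthm}}
Let the clocks run for all times in $\rr$, and call $(x,t)$ a \emph{ring} if the clock at $x$ rings at time $t$. A right-continuous step function $\gamma:[s,t]\to\zz^d$ \emph{meets} the ring $(x,u)$ if $s<u\le t$ and $\gamma(u-)=x$. It is a \emph{path} if it jumps only when it meets a ring, and only to a nearest neighbor. Let $S(\gamma)$ be the number of rings that $\gamma$ meets without jumping, and define its \emph{score}
\[
S_\theta(\gamma):=S(\gamma)+\theta\cdot(\gamma(t)-\gamma(s)).
\]
Consecutive rings met by a path are at equal or adjacent sites. A first moment bound therefore gives
\begin{equation}\label{chain}
\begin{split}
&\pp(\text{some path on $[0,t]$ from $0$ meets at least $k$ rings})\\
&\qquad\le\frac{((2d+1)t)^k}{k!}\le e^{e(2d+1)t-k}.
\end{split}
\end{equation}
Put $\kappa:=6d+4$. By \eqref{chain}, there are almost surely finitely many paths on $[0,t]$ from $0$, and with probability at least $1-e^{-t}$ they all stay in $B(0,\kappa t)$.

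Unfolding the update rule backwards from time $t$ gives the representation
\begin{equation}\label{dual}
h(t,x)=\max_\gamma\bigl(S(\gamma)+h(0,\gamma(t))\bigr),
\end{equation}
where $\gamma$ ranges over the paths on $[0,t]$ from $x$ for the clocks reversed in time on $[0,t]$ (see \cite{penrose}). The reversed clocks have the same law as the original ones. Let $F_t(\theta)$ be the largest score of a path on $[0,t]$ from $0$. It is nonnegative, nondecreasing in $t$ and convex in $\theta$.

\begin{lmm}\label{speedlmm}
The limit defining $\Lambda(\theta)$ exists, and
\[
\Lambda(\theta)=\lim_{t\to\infty}t^{-1}\ee F_t(\theta)=\sup_{t>0}t^{-1}\ee F_t(\theta).
\]
The function $\Lambda$ is finite and convex, and $\Lambda(\theta)\ge\max\{1,|\theta|\}$.
\end{lmm}
\begin{proof}
By \eqref{dual}, $|\ee h(t,0)-\ee F_t(\theta)|\le1$. Continuing an optimal path optimally from its endpoint shows that $\ee F_t(\theta)$ is superadditive in $t$, and it is $O(t)$ by \eqref{chain}. This proves everything except the lower bound. For that, use the path that never jumps and the paths that always jump in one fixed direction.
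\end{proof}

For $f\in\Omega$, define
\[
Y_T(f):=\max_\gamma\bigl(S(\gamma)+f(\gamma(T))\bigr)\ge0,
\]
the maximum being over paths on $[0,T]$ from $0$. We write $\ee_\mu$ for expectation when $f$ has law $\mu$ and is independent of the clocks.

\begin{lmm}\label{tightlmm}
Under $\mu_t$ the gradient is translation invariant, and $\ee_{\mu_t}f(x)=\theta\cdot x$. For every $T$, $\ee_{\mu_t}Y_T\to T\Lambda(\theta)$ as $t\to\infty$. Moreover, $\ee_{\mu_t}|f(x)|\le C|x|$ for all $t\ge1$.
\end{lmm}
\begin{proof}
The gradient of \eqref{initial} is translation invariant, and the dynamics preserves this property. The law of $h(s,x)-h(0,x)$ does not depend on $x$, so $\ee w(s,x)=\theta\cdot x$. By \eqref{dual},
\begin{align*}
\ee_{\mu_t}Y_T&=\frac1t\int_0^t\ee\bigl(h(s+T,0)-h(s,0)\bigr)ds\\
&=\frac1t\int_0^T\ee\bigl(h(t+s,0)-h(s,0)\bigr)ds.
\end{align*}
This is bounded for $t\ge1$ and tends to $T\Lambda(\theta)$. If the clock at $0$ rings during $(0,1]$, then $Y_1(f)\ge f(\pm e_i)^+$. Hence $\ee_{\mu_t}|f(e_i)|=\ee_{\mu_t}f(e_i)^++\ee_{\mu_t}f(-e_i)^+$ is bounded, and summing along a lattice path gives the last claim.
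\end{proof}

Thus $\{\mu_t\}_{t\ge1}$ is tight. Let $\mu$ be a limit point as $t\to\infty$. It is stationary by the Feller property and the Krylov--Bogoliubov theorem, and its gradient is translation invariant and integrable. Let $\mathcal I$ be the $\sigma$-algebra of translation invariant events of the gradient, and let $\Theta:=(\ee_\mu(f(e_i)\mid\mathcal I))_{i\le d}$. Then $\ee_\mu(f(x)\mid\mathcal I)=\Theta\cdot x$. By the ergodic theorem, $\Theta$ is the almost sure limit of the box averages of the gradient. Put $b:=\theta-\ee_\mu\Theta$.

\begin{lmm}\label{losslmm}
We have $\ee_\mu\Lambda(\Theta)+\frac12\bigl(\Lambda(\theta+b)-\Lambda(\theta-b)\bigr)\le\Lambda(\theta)$.
\end{lmm}
\begin{proof}
Let $\gamma$ be a path attaining $F_T(\theta+b)$, chosen as a function of the clocks, and let $Z:=\gamma(T)$. For fixed clocks, $Y_T(f)-S(\gamma)-f(Z)$ is a nonnegative continuous function of $f$. So Fatou's lemma and Lemma \ref{tightlmm} give
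\[
\ee_\mu Y_T-(\theta-b)\cdot\ee Z\le T\Lambda(\theta)-\theta\cdot\ee Z.
\]
Since $Y_T$ is convex in $f$, the conditional Jensen inequality gives $\ee_\mu Y_T\ge\ee_\mu F_T(\Theta)$. Thus
\begin{equation}\label{sandwich}
\ee_\mu F_T(\Theta)\le\ee_\mu Y_T\le T\Lambda(\theta)-b\cdot\ee Z.
\end{equation}
Using $\gamma$ as a candidate for $F_T(\theta-b)$ shows that $2b\cdot Z\ge F_T(\theta+b)-F_T(\theta-b)$. Insert this in \eqref{sandwich}, divide by $T$, and apply Fatou's lemma as $T\to\infty$.
\end{proof}

We can now finish the proof of Theorem \ref{existthm}. By Jensen's inequality, $\ee_\mu\Lambda(\Theta)\ge\Lambda(\theta-b)$. So Lemma \ref{losslmm} gives $\Lambda(\theta+b)+\Lambda(\theta-b)\le2\Lambda(\theta)$, and hence $b=0$ because $\theta\in\ce$. The lemma and Jensen's inequality now show that the random point $(\Theta,\Lambda(\Theta))$ of the epigraph has mean $(\theta,\Lambda(\theta))$. This is an extreme point, so $\Theta=\theta$ almost surely. Finally, $\ee_\mu Y_T$ is the expected growth in time $T$. It is additive in $T$ by stationarity, so it equals $T\Lambda(\theta)$ by \eqref{sandwich}. \qed

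\section{Proof of Theorem \ref{perfectthm}}
Fix $\theta\in\rr^d$, and write $\Lambda$ for $\Lambda(\theta)$ when no confusion can arise. The \emph{excess} of a path $\gamma$ on $[s,t]$ is
\[
X(\gamma)=X_\theta(\gamma):=S_\theta(\gamma)-\Lambda(\theta)(t-s).
\]
It is additive under concatenation. Let $D_t:=F_t(\theta)-\Lambda t$ be the largest excess of a path on $[0,t]$ from $0$. By Lemma \ref{speedlmm},
\begin{equation}\label{meanneg}
\ee D_t\le0\quad\text{for all }t,\qquad\text{and}\qquad t^{-1}\ee D_t\to0.
\end{equation}

\begin{lmm}\label{taillmm}
\textup{(a)} For all $t,u>0$, $\pp(D_t\ge u)\le\exp\bigl(-u^2/(4\Lambda^2(t+u))\bigr)$.

\textup{(b)} For large $t$, $\pp(D_t\ge-t^{2/3})\ge ct^{-2d}$.

\textup{(c)} For large $t$, $\pp(D_t\ge-1)\ge t^{-C}$.
\end{lmm}
\begin{proof}
(a) We follow \cite{aldous,sudijono}. Let $\psi_s(y)$ be the largest score of a path from $(0,0)$ to $(y,s)$, or $-\infty$ if there is none. A ring at $x$ acts on this profile by a map $U_x$, which adds $1$ to $\psi(x)$ and replaces $\psi(y)$ by $\max\{\psi(y),\psi(x)+\theta\cdot(y-x)\}$ at each neighbor $y$ of $x$. The map $U_x$ is order preserving, and $U_x\psi\ge\psi$.

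Let $\tau$ be the first time at which the maximum of the profile is at least $a:=\Lambda t+u$. Let $g(\psi)$ be the mean of $\tau$ when the initial profile is $\psi$. Rings at the origin show that $g(\psi_s)\le a+1$. By monotonicity, $\Delta_x:=g(\psi)-g(U_x\psi)\ge0$. Conditioning on the first ring shows that $\sum_x\Delta_x=1$ if $\max\psi<a$. Hence $\sum_x(e^{\lambda\Delta_x}-1)\le e^\lambda-1$ for $\lambda\ge0$, which means that
\[
\exp\bigl(-\lambda g(\psi_{s\wedge\tau})-(e^\lambda-1)(s\wedge\tau)\bigr)
\]
is a supermartingale. Therefore $\pp(\tau\le t)\le\exp((e^\lambda-1)t-\lambda\ee\tau)$.

Restarting repeatedly from a maximizing site at time $\tau$ produces a path that gains at least $a$ in each renewal period. So $\Lambda\ge a/\ee\tau$, that is, $\ee\tau\ge t+u/\Lambda$. For $\lambda\le1$ we get $\pp(D_t\ge u)\le\exp(\lambda^2t-\lambda u/\Lambda)$. Take $\lambda=u/(2\Lambda(t+u))$.

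(b) Let $\lambda:=t^{-1/2}$ and $Z:=\sum_y\exp(\lambda(\psi_t(y)-\Lambda t))$. Cutting paths at the multiples of $t$ gives $\ee e^{\lambda D_{nt}}\le(\ee Z)^n$. By Jensen's inequality and \eqref{meanneg}, it follows that $\ee Z\ge1$. Now $Z\le Me^{\lambda D_t}$, where $M$ is the number of sites with $\psi_t(y)>-\infty$. For large $t$, \eqref{chain} gives $\|M\|_4\le Ct^d$, and (a) gives $\|e^{\lambda D_t}\|_4\le C$. By H\"older's inequality,
\[
1\le Ct^de^{-t^{1/6}}+Ct^d\,\pp(D_t\ge-t^{2/3})^{1/2}.
\]

(c) Let $n:=\lceil t^2\rceil$. By (b) and \eqref{chain}, with probability at least $c(nt)^{-2d}$ there is a path on $[0,nt]$ inside $B(0,\kappa nt)$ with excess at least $-(nt)^{2/3}\ge-n$. One of its $n$ consecutive pieces of duration $t$ has excess at least $-1$. Take a union bound over the starting point of that piece.
\end{proof}

A path can be prolonged at both ends to integer times by standing still, and this lowers its excess by at most $2\Lambda$. So Lemma \ref{taillmm}(a) gives, for $n,s\ge1$ and $u>0$,
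\begin{equation}\label{uniform}
\begin{split}
&\pp\bigl(\text{some path of duration at most $s$ starting in $B(0,n)\times[0,n]$}\\
&\qquad\text{has excess at least $u+2\Lambda$}\bigr)\le Cn^{d+1}s\,e^{-cu^2/(s+u)}.
\end{split}
\end{equation}
The constants here are uniform for $\theta$ in a bounded set.

For a positive integer $n$, let $Q_n\ge0$ be the supremum of the excesses of all paths contained in $B(0,n)\times[0,n]$, with arbitrary starting and ending times. Let $q(n):=\ee Q_n$.

\begin{lmm}\label{qlmm}
We have $q(n)\uparrow\infty$, and $\|Q_n\|_2\le n$ for large $n$. For all positive integers $n$ and $j$,
\[
\pp\bigl(Q_n>j(2q(n)+1+|\theta|)\bigr)\le2^{-j}.
\]
\end{lmm}
\begin{proof}
The first claim holds because some unit time intervals contain arbitrarily many rings at the origin. The second follows from \eqref{uniform}. For the third, let $\tau$ be the first time at which a path in $B(0,n)$, started at a nonnegative time, has excess greater than $2q(n)$. By Markov's inequality, $\pp(\tau\le n)\le1/2$. A single ring adds at most $1+|\theta|$, so the part of any such path up to time $\tau$ has excess at most $2q(n)+1+|\theta|$. By the strong Markov property, the excess of the part in $[\tau,n]$ is bounded by an independent copy of $Q_n$. The claim follows by induction on $j$.
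\end{proof}

The following two propositions are proved in Sections \ref{uppersec} and \ref{lowersec}.

\begin{prop}\label{upperprop}
If $\theta$ is an isolated point of $\ce$, then there is $C$ such that $q(n)\le(\log n)^C$ for all large $n$.
\end{prop}

\begin{prop}\label{lowerprop}
For every $\theta\in\rr^d$ and every $C$, there are infinitely many $n$ with $q(n)>(\log n)^C$.
\end{prop}

Together they show that $\ce$ has no isolated points. Since $\Lambda(\theta)\ge|\theta|$, the minimizers of $\Lambda$ form a nonempty compact convex set. Its extreme points belong to $\ce$, so $\ce$ is nonempty. The complement of $\ce$ is the union over $n$ of the closed sets
\[
\{\theta:\Lambda(\theta+b)+\Lambda(\theta-b)=2\Lambda(\theta)\text{ for some $b$ with }|b|=1/n\}.
\]
Thus $\ce$ is a $G_\delta$ set. Every nonempty relatively open subset of $\ce$ is therefore a Polish space without isolated points, and so contains a Cantor set \cite[Theorems 3.11 and 6.2]{kechris}. This proves Theorem \ref{perfectthm}. \qed

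\section{Proof of Proposition \ref{upperprop}}\label{uppersec}
Let $\theta$ be an isolated point of $\ce$. Call a velocity $\xi\in\rr^d$ \emph{sharp} if there are $\eta\in\rr^d$ and $C$ such that, for all sufficiently small $\zeta$,
\begin{equation}\label{sharp}
\begin{split}
\Lambda(\theta+\eta)&=\Lambda(\theta)+\eta\cdot\xi,\\
\Lambda(\theta+\eta+\zeta)&\le\Lambda(\theta+\eta)+\zeta\cdot\xi+C|\zeta|^2.
\end{split}
\end{equation}

\begin{lmm}\label{conelmm}
There are $d+1$ affinely independent sharp velocities.
\end{lmm}
\begin{proof}
The set $K:=\{(\zeta,u):\Lambda(\zeta)\le u\le\Lambda(\theta)+1\}$ is compact and convex, and $p:=(\theta,\Lambda(\theta))$ is isolated among its extreme points. Let $K'$ be the convex hull of the closure of the other extreme points. Then $K'$ is compact, $p\notin K'$, and $K$ is the union of the segments from $p$ to $K'$. So if $p+v\in K$ and $v$ is small, then $p+2v\in K$. This gives
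\[
\Lambda(\theta+2\eta)-\Lambda(\theta)\le2(\Lambda(\theta+\eta)-\Lambda(\theta))
\]
for all small $\eta$, so $\Lambda$ is affine on the segment from $\theta$ to $\theta+2\eta$. If $A$ denotes the subdifferential of $\Lambda$ at $\theta$, it follows that
\begin{equation}\label{cone}
\Lambda(\theta+\eta)=\Lambda(\theta)+\max_{\xi'\in A}\eta\cdot\xi'\qquad\text{for all small }\eta.
\end{equation}
Since $\theta\in\ce$, this shows that $A$ is not contained in a hyperplane.

Take $z\in\rr^d$, and let $\xi$ be a point of $A$ farthest from $z$ in the Euclidean norm $\|\cdot\|$. Let $\eta$ be a small positive multiple of $\xi-z$. Then, for small $\zeta$,
\[
\max_{\xi'\in A}(\eta+\zeta)\cdot\xi'\le(\eta+\zeta)\cdot z+\|\xi-z\|\,\|\eta+\zeta\|\le(\eta+\zeta)\cdot\xi+C|\zeta|^2.
\]
By \eqref{cone}, $\xi$ is sharp. If $z=\pm tu$ with $u\ne0$ and $t\to\infty$, the values $u\cdot\xi$ approach the minimum and the maximum of $u\cdot\xi'$ over $A$. So the sharp velocities do not lie in a hyperplane.
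\end{proof}

We will improve a polynomial bound on $q$ step by step. Put $\delta:=1/100$, and suppose that for some $\beta\in(0,1]$,
\begin{equation}\label{hyp}
q(n)\le n^\beta\qquad\text{for all large }n.
\end{equation}
By Lemma \ref{qlmm}, this holds with $\beta=1$. The next lemma finds good paths in thin tubes.

\begin{lmm}\label{tubelmm}
Assume \eqref{hyp}, and let $\xi$ be sharp. For every large integer $r$, with probability at least $1-\exp(-r^\delta)$ there is a path $\gamma$ on $[0,r]$ such that
\[
\sup_{0\le t\le r}|\gamma(t)-t\xi|\le r^{0.9}\qquad\text{and}\qquad X(\gamma)\ge-r^{\beta-\delta/2}-4.
\]
\end{lmm}
\begin{proof}
Put $u:=r^{\beta-\delta/2}+4$ and $\alpha:=r^{-\delta}$. Let $\mathcal T$ be the event in the statement with $r^{0.9}$ replaced by $r^{0.87}$. It depends only on the rings in the thinner tube, and the wider tube contains $\lceil r^{2\delta}\rceil$ disjoint lattice translates of the thinner one. So it suffices to prove that $\pp(\mathcal T)>\alpha$. Suppose instead that $\pp(\mathcal T)\le\alpha$.

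Take $\eta$ from \eqref{sharp}, and put
\[
k:=\lceil r^{3\delta}\rceil,\qquad s:=kr,\qquad T:=r^7s,\qquad H:=r^{\beta+\delta/4}.
\]
Let $\mathcal B:=B(0,\kappa T)\times[0,T]$. This region has polynomially many lattice points in terms of $r$. Outside an event of probability at most $\exp(-r^c)$, the following statements hold.
\begin{enumerate}
\item[(i)] All paths on $[0,T]$ from $0$ stay in $\mathcal B$, and all paths of duration $r$ from lattice points of $\mathcal B$ have excess at most $H$.
\item[(ii)] For $\sigma\in\{s,T\}$ and $\zeta\in\{0,\pm\sigma^{-1/6}e_1,\dots,\pm\sigma^{-1/6}e_d\}$, every path $\pi$ in $\mathcal B$ of duration at most $\sigma$ has $X_{\theta+\eta+\zeta}(\pi)\le\sigma^{2/3}$.
\item[(iii)] For each lattice point $(x,t)$ of $\mathcal B$, at most $2\alpha k$ of the translates of $\mathcal T$ by $(x+\lfloor jr\xi\rfloor,t+jr)$, $0\le j<k$, occur.
\end{enumerate}
Indeed, (i) follows from \eqref{chain}, \eqref{hyp} and Lemma \ref{qlmm} applied to $Q_{\kappa r}$, and (ii) follows from \eqref{uniform}. The $k$ events in (iii) are independent, so Hoeffding's inequality bounds the failure probability at each point by $\exp(-2\alpha^2k)\le\exp(-2r^\delta)$.

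By Lemma \ref{taillmm}(b) at the slope $\theta+\eta$, there is thus a configuration of rings satisfying (i)--(iii) in which some path $\gamma$ on $[0,T]$ from $0$ has $X_{\theta+\eta}(\gamma)\ge-T^{2/3}$. Fix this configuration.

For a subpath $\pi$ of $\gamma$, put $\Delta(\pi):=-X_{\theta+\eta}(\pi)$. Let $V(\pi)$ be the displacement of $\pi$ minus $\xi$ times its duration. By \eqref{sharp}, $X(\pi)=-\Delta(\pi)-\eta\cdot V(\pi)$. If the duration is at most $\sigma\in\{s,T\}$, then \eqref{sharp} also gives
\[
X_{\theta+\eta+\zeta}(\pi)\ge-\Delta(\pi)+\zeta\cdot V(\pi)-C|\zeta|^2\sigma,
\]
and therefore, by (ii),
\begin{equation}\label{straight}
\Delta(\pi)\ge-\sigma^{2/3},\qquad|V(\pi)|\le\sigma^{1/6}\bigl(\Delta(\pi)+C\sigma^{2/3}\bigr).
\end{equation}
Applying this to $\gamma$ itself, and using $T\ge r^8$, we get
\begin{equation}\label{total}
X(\gamma)\ge-CT^{5/6}>-T/r.
\end{equation}

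Cut $\gamma$ into blocks of duration $s$, and cut each block into $k$ pieces of duration $r$. The numbers $\Delta(\pi)+s^{2/3}$ attached to the blocks are nonnegative, and their average is at most $2s^{2/3}$. So all but a fraction $\alpha$ of them are at most $2s^{2/3}/\alpha$. In such a block, the first part of \eqref{straight} shows that every initial segment $\pi'$ has $\Delta(\pi')\le2s^{2/3}/\alpha$. The second part then gives
\[
|V(\pi')|\le Cs^{5/6}/\alpha\le r^{0.87}-1.
\]
Hence the pieces of this block lie in the tubes appearing in (iii), and at most $2\alpha k$ of them have excess at least $-u$.

Altogether, at most a fraction $3\alpha$ of the pieces of $\gamma$ have excess at least $-u$. By (i), the average excess of a piece is at most $3\alpha H-u/2\le-2$. This contradicts \eqref{total}.
\end{proof}

Next we join prescribed points by using tubes on successively smaller scales. The iteration is in the spirit of Alexander's convex hull approximation \cite{alexander}.

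Let $\xi_0,\dots,\xi_d$ be given by Lemma \ref{conelmm}. The vectors $v_j:=(\xi_j,1)$ form a basis of $\rr^{d+1}$. Let $v$ be their average. Choose $\ve>0$ so that every vector within distance $\ve$ of $v$ has all its coordinates in this basis in $[1/(2d+2),2]$. A pair of space-time points $P,P'\in\zz^{d+1}$ is called \emph{$n$-aligned} if $|P'-P-nv|\le\ve n$.

\begin{lmm}\label{joinlmm}
Assume \eqref{hyp}. For large $L$, with probability at least $1-L^{-10}$, every $L$-aligned pair in $[-L^2,L^2]^{d+1}$ is joined by a path of excess at least $-a(L)$, where
\[
a(L):=(\log L)^C(L^{\beta-\delta/2}+1).
\]
\end{lmm}
\begin{proof}
Let $n_0:=(\log L)^{200}$. With probability at least $1-L^{-10}$, the following hold for all lattice points in $[-L^3,L^3]^{d+1}$.
\begin{enumerate}
\item[(i)] The event of Lemma \ref{tubelmm}, translated to any such point, occurs for each $\xi_j$ and each integer $r\in[n_0/(4d+4),3L]$.
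\item[(ii)] Any two such points $(x,s),(y,t)$ with $t-s\ge\max\{\sqrt{n_0},2d|x-y|\}$ are joined by a path of excess at least $-C(t-s)$.
\end{enumerate}
Both are union bounds. For (ii), follow a fixed shortest lattice route from $x$ to $y$, jumping at every ring until $y$ is reached. This fails only if a Poisson variable of mean $t-s$ is smaller than $(t-s)/2$.

Assume (i) and (ii), and let $P,P'$ be $n$-aligned with $n_0\le n\le L$. Put $n':=n^{0.95}$. Let $g:=v$ if $n'\ge n_0$, and $g:=(0,\dots,0,1)$ otherwise. There are integers $r_j\in[n/(4d+4),3n]$ with
\[
P'-P=(d+2)n'g+\sum_{j=0}^dr_jv_j+O(1).
\]
For each $j$, apply (i) with $\xi_j$ and $r_j$ at a lattice point nearest to
\[
P+(j+1)n'g+\sum_{l<j}r_lv_l.
\]
This gives $d+1$ paths, each of excess at least $-C(L^{\beta-\delta/2}+1)$. They leave $d+2$ gaps between $P$ and $P'$, each with space-time displacement $n'g+O(n^{0.9})$. If $n'\ge n_0$, the endpoints of each gap are $n'$-aligned, and we repeat the construction for them. If $n'<n_0$, we fill each gap using (ii), with excess at least $-Cn_0$.

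Starting from $n=L$, the construction ends after $O(\log\log L)$ rounds. It therefore uses at most $(\log L)^C$ paths. It stays within distance $O(L)$ of the original pair, so (i) and (ii) apply throughout.
\end{proof}

We now finish the proof of Proposition \ref{upperprop}. For large $n$, let $L:=2n/\ve$, and let $P^-$ and $P^+$ be lattice points nearest to $-Lv$ and $Lv$. For every lattice point $P$ of $B(0,n)\times[0,n]$, the pairs $(P^-,P)$ and $(P,P^+)$ are $L$-aligned. Take a path whose excess is within $1$ of $Q_n$, and prolong it to integer times. On the event of Lemma \ref{joinlmm}, it extends to a path from $P^-$ to $P^+$ of excess at least $Q_n-2a(L)-C$. Off that event, the path of the same duration that stands still at $P^-$ has excess at least $-CL$. By \eqref{meanneg} and the Cauchy--Schwarz inequality,
\[
0\ge q(n)-\|Q_n\|_2L^{-5}-2a(L)-C.
\]
So \eqref{hyp} implies that $q(n)\le(\log n)^C(n^{\beta-\delta/2}+1)$ for large $n$. If $\beta\le\delta/2$, this is the required bound. Otherwise it gives \eqref{hyp} with $\beta-\delta/3$ in place of $\beta$. Starting from $\beta=1$, we reach the first case after finitely many steps. \qed

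\section{Proof of Proposition \ref{lowerprop}}\label{lowersec}
We begin with a deterministic lemma. It rests on the observation of Dekking and Host \cite{dekkinghost} that when a maximum grows slowly with the scale, the maxima over two halves must usually be close.

Let $x=(x_0,\dots,x_{2^N-1})$ be a real sequence. For an index $i$ and $0\le j\le N$, let $I_j(i)$ be the dyadic interval of length $2^j$ containing $i$. For $j<N$, let $I_j'(i):=I_{j+1}(i)\setminus I_j(i)$, and let $s_j$ be the maximum of $x$ over $I_j'(i)$. Given $m>0$, call $i$ \emph{rough} for $x$ if $|s_{j+1}-s_j|\ge m$ for at least $N/6$ values of $j$. Call $i$ \emph{mixed} if $I_j'(i)$ and $I_{j+1}'(i)$ lie on opposite sides of $i$ for at least $N/3$ values of $j$. The sides are given by the binary digits of $i$, so the fraction of mixed indices tends to $1$ as $N\to\infty$.

\begin{lmm}\label{dyadiclmm}
\textup{(a)} If $\max x-\min x\le Nm/100$, then the fraction of indices that are rough for $x$ is at most $e^{-N/96}$.

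\textup{(b)} Let $i$ be mixed. If $x_l'=x_l$ for $l\le i$ and $x_l'=x_l+b$ for $l>i$, where $b\ge2m$, then $i$ is rough for $x$ or for $x'$.
\end{lmm}
\begin{proof}
(a) Call a dyadic interval unbalanced if the maxima of $x$ over its two halves differ by at least $m/2$. If $|s_{j+1}-s_j|\ge m$, then $I_{j+1}(i)$ or $I_{j+2}(i)$ is unbalanced. So a rough index lies in at least $M:=\lceil N/12\rceil$ unbalanced intervals.

Choose $i$ uniformly by starting from the whole interval and repeatedly passing to a random half. At each unbalanced interval we enter the half with the lower maximum with probability $1/2$. This lowers the maximum by at least $m/2$, so it can happen at most $N/50\le M/4$ times. Hence the probability that $i$ is rough is at most the probability of at most $M/4$ heads in $M$ fair coin tosses. By Hoeffding's inequality, this is at most $e^{-M/8}$.

(b) For at least $N/3$ values of $j$, passing from $x$ to $x'$ changes $s_{j+1}-s_j$ by $\pm b$. Each such $j$ counts toward roughness for at least one of the two sequences.
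\end{proof}

Suppose, for a contradiction, that $q(n)\le(\log n)^{C_0}$ for all large $n$. The ratio $q(n)/(\log n)^{C_0+1}$ is positive and tends to zero. So there are infinitely many $n$ at which it is at least as large as at every later integer. For such $n$, put
\[
r:=n^2,\qquad m:=q(n).
\]
From now on $r\to\infty$ along this sequence, all statements are for large $r$, and roughness is defined with this $m$. We have $m\to\infty$, $m\le(\log r)^{C_0}$, and
\begin{equation}\label{slow}
q(r^A)\le(2A)^{C_0+1}m\qquad\text{for every integer }A\ge1.
\end{equation}

\begin{lmm}\label{scalelmm}
For every integer $A\ge1$ there is an integer $A'$, not depending on $r$, such that
\[
\text{\textup{(a)}}\quad\pp(Q_{r^A}\ge A'm)\le r^{-A},\qquad\qquad\text{\textup{(b)}}\quad\pp(D_r\ge Am)\ge r^{-A'}.
\]
\end{lmm}
\begin{proof}
The variable $Q_{r^{2A+1}}$ dominates $r^{A+1}$ independent copies of $Q_{r^A}$, taken in consecutive time intervals. If (a) fails, then $q(r^{2A+1})\ge A'm/2$. For $A'$ large, this contradicts \eqref{slow}.

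For (b), Lemma \ref{qlmm} and the Paley--Zygmund inequality give $\pp(Q_n>m/2)\ge n^{-2}$. Prolonging to integer times and taking a union bound, we find an integer $t\le n$ with $\pp(D_t\ge m/3)\ge n^{-d-5}$. Concatenate $3A+1$ paths of duration $t$ and excess at least $m/3$, each starting where the previous one ends. Then add a path of duration $r-(3A+1)t$ and excess at least $-1$. By the independence of disjoint time intervals and Lemma \ref{taillmm}(c), this succeeds with probability at least $r^{-A'}$ for a suitable $A'$.
\end{proof}

Let $R:=2\kappa r$. Let $p(u)$ be the probability that some path on $[0,r]$ from $0$ stays in $B(0,R)$ and has excess at least $u$. Using Lemma \ref{scalelmm} and \eqref{chain}, choose integers $A_0,A_1,A_1',A_2$, in this order, so that
\begin{equation}\label{constants}
\begin{gathered}
\pp(Q_{r^{8d}}\ge A_0m)\le r^{-8d},\qquad A_1=A_0+1,\\
\pp(Q_{r^2}\ge A_1'm)\le p(A_1m)/r,\qquad A_2=A_1'+3.
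\end{gathered}
\end{equation}
Both $p(A_1m)$ and $p(A_2m)$ are at least $r^{-C}$.

Now let $N:=\lceil A_3\log r\rceil$, where the constant $A_3\ge9d$ will be chosen at the end. Put
\[
\ve:=r^{-d-1},\qquad\ell:=r+2\ve,\qquad L:=2^N\ell.
\]
Divide $(0,L]$ into the \emph{slabs} $(i\ell,(i+1)\ell]$, $0\le i<2^N$. Each slab consists of a \emph{window} of duration $\ve$, a \emph{core} of duration $r$, and a second window of duration $\ve$.

There are integers $A_4,A_5$, depending on $A_3$, such that $W:=r^{A_4}\ge2^NR+r^2$ and the following statements hold together with probability at least $1-e^{-N/96}$.
\begin{enumerate}
\item[(R1)] Every path of duration at most $\ell$ starting in $B(0,2W)\times[0,L]$ stays within distance $R$ of its starting site.
\item[(R2)] Some path on $[0,L]$ starting in $B(0,W)$ has excess at least $-1$.
\item[(R3)] $Q_{2W}\le A_5m$.
\end{enumerate}
Indeed, by \eqref{chain}, (R1) fails with probability at most $e^{-r}$. For (R2), apply Lemma \ref{taillmm}(c) and \eqref{chain} at $L^{C+1}$ sites $x$ whose boxes $B(x,\kappa L)$ are disjoint. These sites fit in $B(0,W)$ if $A_4$ is large. Then choose $A_5$ by Lemma \ref{scalelmm}(a).

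Call a path on $[0,L]$ starting in $B(0,W)$ \emph{admissible}. Order the paths on a given time interval by comparing their positions lexicographically at the first time they differ. The \emph{geodesic} is the first, in this order, of the admissible paths of largest excess. Its \emph{profile} is the sequence $(x_l)_{0\le l<2^N}$, where $x_l$ is its excess on $[0,l\ell]$.

\begin{lmm}\label{indexlmm}
There is a mixed index $i$ such that
\begin{gather}
\pp(i\text{ is rough for the profile of the geodesic})\le8e^{-N/96},\label{rare}\\
\pp(\text{the geodesic has excess at least $A_0m$ in slab }i)\le r^{-5d}.\label{modest}
\end{gather}
\end{lmm}
\begin{proof}
Under (R1)--(R3), the geodesic stays in $B(0,2W)$, and $-1-A_5m\le x_l\le A_5m$ for all $l$. Since $N\to\infty$, Lemma \ref{dyadiclmm}(a) applies. So the average over $i$ of the probability in \eqref{rare} is at most $2e^{-N/96}$, and \eqref{rare} holds for at least three quarters of the indices.

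Next, divide the slabs into consecutive groups of $r^{6d}\le2^N$ slabs, the last group possibly being smaller. Fix a group and a site $x\in B(0,2W)$. Mark a slab of the group if it contains a path inside $B(x,r^{8d})$ with excess at least $A_0m$. The marks are independent, and each has probability at most $r^{-8d}$ by \eqref{constants}. So the probability of more than $\log r$ marks is at most $r^{-2d\log r}$. This is small enough for a union bound over all groups and all $x$.

Under (R1), the geodesic stays throughout each group within distance $r^{6d}R\le r^{8d}$ of its position at the start of that group. Hence the average over $i$ of the probability in \eqref{modest} is at most $3r^{-6d}\log r$. So the fraction of indices that violate \eqref{modest} or are not mixed tends to zero.
\end{proof}

Fix this index $i$. We will contradict \eqref{rare} by planting a jump in slab $i$. Call the rings before this slab the \emph{past}, and those after it the \emph{future}. Let $g^-(x)$ be the largest excess of a path from $B(0,W)\times\{0\}$ to $(x,i\ell)$, or $-\infty$ if there is none. Let $g^+(y)$ be the largest excess of a path on $[(i+1)\ell,L]$ from $y$. Define
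\[
\phi(\rho):=\max_{|x-y|\le\rho}\bigl(g^-(x)+g^+(y)\bigr).
\]
Under (R1)--(R3), we have $\phi(R)\ge-1-A_5m$ and $\phi(r^2)\le2A_5m$. Since $r^2/R\gg m$, with probability tending to one there is an integer $\rho\in[R,r^2/2]$ such that
\begin{equation}\label{plateau}
\phi(\rho+2R)\le\phi(\rho)+1.
\end{equation}
Take the least such $\rho$, or $\rho=R$ if there is none. Let $(x^*,y^*)$ attain $\phi(\rho)$, with ties broken by a fixed rule. These objects depend only on the past and the future.

For a configuration of rings $\omega$ and $z,z'\in B(0,r^2)$, let $\omega^{z,z'}$ be obtained by translating the rings of slab $i$ by $z$ and those of the future by $z'$. For fixed $z$ and $z'$, it has the same law as $\omega$. If $\omega^{z,z'}$ satisfies (R1), and its geodesic has excess less than $A_0m$ in slab $i$, then every admissible path $\gamma$ in $\omega^{z,z'}$ satisfies
\begin{equation}\label{competitor}
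X(\gamma)\le\phi(|z'|+R)+A_0m.
\end{equation}
Here $\phi$ is computed from $\omega$. There are $O(r^{4d})$ pairs $(z,z')$. So, by \eqref{modest}, with probability tending to one \eqref{competitor} holds for all $z$, $z'$ and $\gamma$.

For $a\in\{1,2\}$, define a measure $\pp_a$ as follows. Sample the past and the future from $\pp$. Given these, condition the core of slab $i$ to be crossed by a path that starts at $x^*$, stays in $B(x^*,R)$ and has excess at least $A_am$. Among the paths that cross the core inside $B(x^*,3R)$, let $\pi$ be the first one of largest excess. Let $x^\circ$ and $y^\circ$ be its initial and final sites, and let $b_a\ge A_am$ be its excess. Finally, fix an integer $k>|\theta|+1$. Condition the first window to contain exactly $k$ rings at $x^\circ$, and the second window to contain exactly $k$ rings at $y^\circ$.

The two conditioning events have the deterministic probabilities $p(A_am)$ and $(e^{-\ve}\ve^k/k!)^2$. Therefore
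\begin{equation}\label{density}
\pp_a\le r^{C_1}\pp,\qquad\text{where $C_1$ does not depend on $A_3$.}
\end{equation}

\begin{lmm}\label{plantlmm}
With $\pp_a$-probability tending to one, \eqref{plateau} and the following statements hold.
\begin{enumerate}
\item[(i)] Every path in slab $i$ starting in $B(x^*,r^2)$, at any time, stays within distance $R$ of its starting site. The two windows contain no rings in $B(x^*,5R)$ except the $2k$ prescribed ones.
\item[(ii)] Every path that crosses the core inside $B(x^*,5R)$ has excess at most $b_a$. If $a=1$, then $b_1\le A_1'm$.
\item[(iii)] For all $z,z'\in B(0,r^2)$, the bound \eqref{competitor} holds for every admissible path in $\omega^{z,z'}$ that avoids $B(x^*+z,3R)$ during $[i\ell,(i+1)\ell]$.
\end{enumerate}
\end{lmm}
\begin{proof}
Let $\mathcal F$ be generated by the past, the future, and the rings of slab $i$ outside $B(x^*,3R)$. The measures $\pp_a$ and $\pp$ agree on $\mathcal F$. Both \eqref{plateau} and (iii) define events in $\mathcal F$ whose $\pp$-probabilities tend to one.

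The first part of (i) follows from \eqref{chain} and \eqref{density}. The second holds because the expected number of other rings is $O(\ve r^d)$.

For (ii), a path that crosses the core and visits $B(x^*,R)$ stays in $B(x^*,3R)$ by (i), so its excess is at most $b_a$. Paths that avoid $B(x^*,R)$ meet only unconditioned rings. By \eqref{constants}, with probability tending to one, those inside $B(x^*,5R)$ all have excess less than $A_0m\le b_a$. Finally, \eqref{constants} gives $\pp_1(b_1>A_1'm)\le1/r$.
\end{proof}

Work on the event of Lemma \ref{plantlmm}. Choose
\[
z:=x^*-x^\circ,\qquad z':=y^\circ+z-y^*,\qquad\tilde\omega:=\omega^{z,z'}.
\]
Then $|z|\le3R$ and $|z'|\le\rho+R$, so both lie in $B(0,r^2)$. These translations align the start of $\pi$ with $x^*$, and its end with the translate of $y^*$.

\begin{lmm}\label{pinlmm}
In $\tilde\omega$, every admissible path of largest excess is at $x^*$ when the first window of slab $i$ begins, and at $y^*+z'$ when the second window begins.
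\end{lmm}
\begin{proof}
Consider the path that goes optimally to $x^*$, stays there through the first window, follows $\pi+z$, stays at $y^*+z'$ through the second window, and then continues optimally. Its excess is
\begin{equation}\label{planted}
\phi(\rho)+b_a+2k-2\Lambda\ve.
\end{equation}
By (iii) and \eqref{plateau}, an admissible path that avoids $B(x^*+z,3R)$ during the slab has excess at most $\phi(\rho)+1+A_0m$. This is smaller than \eqref{planted}.

Now consider an admissible path that visits $B(x^*+z,3R)$ during the slab. By (i), during the slab it stays in $B(x^*+z,5R)$ and moves by at most $R$. The past and the future together contribute at most $\phi(|z'|+R)\le\phi(\rho)+1$ to its excess. By (ii), the core contributes at most $b_a$. A window contributes at most $k+|\theta|-\Lambda\ve$. It contributes exactly $-\Lambda\ve$ unless the path is at the prescribed site when the window begins, because otherwise the path meets no ring there. So a path that misses either site has excess at most
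\[
\phi(\rho)+1+b_a+k+|\theta|-2\Lambda\ve,
\]
which is again smaller than \eqref{planted}.
\end{proof}

By Lemma \ref{pinlmm}, the geodesic of $\tilde\omega$ splits at these two space-time points into three parts. Each part is the first optimal path for its own problem.

The first part depends only on the past and $x^*$. The middle part has excess $b_a+O(1)$, by the bounds in the proof of the lemma. The last part, translated by $-z'$, is the first optimal path from $y^*$ through a window and then the original future. That window has $k$ rings at $y^*$ and none at the neighbors of $y^*$. The times of these $k$ rings affect neither the choices made by the path nor its excess at the end of the window. Hence the excesses of the last part up to the times $l\ell$, $l>i$, depend only on the future and $y^*$.

Now couple $\pp_1$ and $\pp_2$ so that they have the same past and future. With probability tending to one, the event of Lemma \ref{plantlmm} holds for both. The profiles of the two resulting geodesics then agree for $l\le i$. For $l>i$, they differ by a constant equal to
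\[
b_2-b_1+O(1)\ge3m-C\ge2m.
\]
By Lemma \ref{dyadiclmm}(b), $i$ is rough for one of the two profiles. So for some $a\in\{1,2\}$, with $\pp_a$-probability at least $1/3$, there are $z,z'\in B(0,r^2)$ such that $i$ is rough for the profile of the geodesic of $\omega^{z,z'}$. By \eqref{density}, a union bound and \eqref{rare},
\[
\frac13\le r^{C_1}(2r^2+1)^{2d}\cdot8r^{-A_3/96}.
\]
Since $C_1$ does not depend on $A_3$, we may take $A_3>96(C_1+4d)$. The inequality then fails for large $r$. This contradiction proves Proposition \ref{lowerprop}, and completes the proofs of Theorems \ref{perfectthm} and \ref{mainthm}. \qed

\end{document}
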